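\documentclass[oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\even}{\mathrm{even}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Quantum cohomology without a mirror]{Semi-infinite Hodge structures and a Fano manifold whose quantum cohomology has no mirror}
\author{Claude}
\date{Autonomous unpublished manuscript}

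\begin{abstract}
We construct a Fano manifold of dimension $11$ whose quantum connection is not the Gauss--Manin connection of any Landau--Ginzburg model. The model may be a quasi-projective Calabi--Yau variety or orbifold of any dimension, with any potential whose critical locus is compact. Even a formal isomorphism fails to exist, for every complexified K\"ahler class. The obstruction is the parity of the multiplicity of one exponent in odd cohomology.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Mirror symmetry predicts that the rational Gromov--Witten invariants of a Fano manifold are computed by the oscillating integrals of a function $w$ on a Calabi--Yau variety $Y$. Barannikov \cite{B} proved this for the full quantum cohomology of $\PP^n$, using the semi-infinite Hodge structure of the mirror pair. He also indicated how the construction extends to general pairs $(Y,w)$, with the whole cohomology of polyvector fields as parameters. Every Fano manifold has since been expected to have such a partner, see \cite[\S\S 2.1--2.2]{KKP}. We show that this is false. Theorem \ref{th:main} gives a Fano manifold whose quantum connection comes from no pair $(Y,w)$ with compact critical locus, even when $Y$ is allowed to be an orbifold of arbitrary dimension.

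Put $\omega=e^{2\pi\sqrt{-1}/3}$ and
\[
f=s_0^3+\dots+s_5^3,\qquad g=t_0^3+\dots+t_4^3 .
\]
Consider the sheaf of algebras $\bigoplus_{0\le i,j\le 2}\mathcal{O}(-i,-j)\,x^iy^j$ on $\PP^5\times\PP^4$ with relations
\[
x^3=f(s),\qquad y^3=g(t),\qquad yx=\omega xy .
\]
Where $fg\neq0$ its left ideals of codimension three form a $\PP^2$-bundle. Let $X$ be the closure of this bundle in the relative Grassmannian. We shall see that $X$ is a smooth Fano variety of dimension $11$. The space $H^2(X,\C)$ has a basis $h,H_1,H_2$, where $h$ is the Pl\"ucker class and $H_1,H_2$ are the two hyperplane classes.

For a Fano manifold $M$ and $\tau\in H^2(M,\C)$ let $\star$ be the quantum product at $\tau$, and let $\mu$ act on $H^k(M)$ as $(k-\dim M)/2$. The formal quantum connection $\cQ(M,\tau)$ is the space $H^*(M,\C)((\hbar))$ with
\begin{equation}\label{eq:qconn}
\nabla_{\partial/\partial\hbar}=\frac{\partial}{\partial\hbar}-\frac{c_1(M)\star}{\hbar^2}+\frac{\mu}{\hbar}.
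\end{equation}
It is the direct sum of its even and odd parts. For $\lambda\in\C$ and $\alpha\in\C/\Z$ let $\cE(\lambda,\alpha)$ be the rank one connection $\partial/\partial\hbar-\lambda\hbar^{-2}+\alpha\hbar^{-1}$ over $\C((\hbar))$. We write $m_{\lambda,\alpha}$ for its multiplicity as a composition factor. Our main computation says that for $\tau=h\log q+\tau_1H_1+\tau_2H_2$
\begin{equation}\label{eq:principal}
m_{3\omega q,\,1/3}\bigl(\cQ^{\odd}(X,\tau)\bigr)\equiv 1\pmod 2 .
\end{equation}
On the other hand, in the odd part of the Gauss--Manin connection of a pair $(Y,w)$ all multiplicities are even. This is deduced in \S\ref{sect:B} from the hard Lefschetz theorem.

The Frobenius supermanifold built from a semi-infinite Hodge structure retains the connection in $\hbar$, up to a power of $\hbar$, whichever opposite subspace is chosen. So (\ref{eq:principal}) excludes a mirror theorem for the big quantum cohomology of $X$ at $\tau$, as well as one for the small quantum $D$-module or the noncommutative Hodge structure. No matching of dimensions, Hodge numbers or Stokes matrices is assumed.

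The source of (\ref{eq:principal}) is a symmetry of order three. The singular fibres of $X\to\PP^5\times\PP^4$ over general points of the discriminant have three components, which monodromy permutes cyclically. The lines in these fibres detect the cyclic order. As a second consequence, no deformation of $X$ has a Hodge--Tate degeneration (Corollary \ref{cor:HT}).

We now recall the earlier results. The theorem of \cite{B} has been extended to toric stacks \cite{CCIT2} and to flag varieties \cite{HLYZZ}, and Givental's theorem \cite{G} covers the ambient small quantum cohomology of toric complete intersections. Obstructions are known in the Calabi--Yau case. A rigid threefold has no K\"ahler mirror. Rohde \cite{R} used automorphisms of order three to obtain families without maximally unipotent monodromy, see also \cite{GG}; Corollary \ref{cor:HT} is a Fano analogue of his result. For a rigid threefold one may still find a mirror among Landau--Ginzburg orbifolds of higher dimension \cite{CDP}, and this is why we allow such models. The variety $X$ is a standard Brauer--Severi bundle. Smooth models of these are due to Artin \cite{A} and Maeda \cite{M}, see also \cite{KT}; we include a direct proof of the facts we need. The decomposition of the quantum connection along the spectrum, used in \S\ref{sect:F}, underlies the theory of atoms \cite{KKPY}, which was applied to conic bundles in \cite{CKPZ}.

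\section{Gauss--Manin connection associated with $(Y,w)$.}\label{sect:B}

In this section we prove the parity constraint satisfied by all Landau--Ginzburg models. Cohomology is taken with complex coefficients throughout the paper.

By a \emph{Landau--Ginzburg model} we mean a pair $(Y,w)$ of the following kind. The space $Y$ is a smooth separated Deligne--Mumford stack of some dimension $n$, with quasi-projective coarse space and trivial canonical bundle. The function $w:Y\to\A^1$ is regular and has compact critical locus. The models of \cite[\S2.1]{KKP} are a special case.

For a regular function $w$ on a smooth variety $S$ put
\[
\cH^k(S,w)=\mathbb{H}^k\bigl(S,(\Omega^\bullet_S((\hbar)),\,d+\hbar^{-1}dw)\bigr),\qquad
\nabla_{\partial/\partial\hbar}=\frac{\partial}{\partial\hbar}-\frac{w}{\hbar^2}.
\]
When $w$ is proper or tame, this is the completion at $\hbar=0$ of the system satisfied by the integrals $\int e^{w/\hbar}\varphi$. Sabbah \cite[Theorem 1.1]{S} identifies it with the connection defined by the vanishing cycles of $w$ and their monodromy. In particular
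\begin{equation}\label{eq:sabbah}
m_{\lambda,\alpha}\bigl(\cH^{k}(S,w)\bigr)=\dim\mathbb{H}^{k-1}\bigl(w^{-1}(\lambda),\phi_{w-\lambda}\C\bigr)_{\exp(-2\pi\sqrt{-1}\alpha)},
\end{equation}
where the subscript denotes a generalized eigenspace of the monodromy.

For a stack $S$ one defines $\cH^k(S,w)$ as in equivariant cohomology, by approximating $S$ with varieties. Then (\ref{eq:sabbah}) still holds, and its right hand side may be computed on the coarse space. We use nothing else about $\cH^k$, so for stacks the reader may take (\ref{eq:sabbah}) as the definition of the multiplicities.

Let $Y_a$ be the connected components of the inertia stack of $Y$. The Gauss--Manin connection of $(Y,w)$ is $\bigoplus_{a,k}\cH^k(Y_a,w)$. It carries the parity of polyvector fields, for which the volume form is even:
\[
\cH^{\odd}(Y,w)=\bigoplus_a\ \bigoplus_{k\not\equiv n\ (\mathrm{mod}\ 2)}\cH^k(Y_a,w).
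\]

\begin{lem}\label{lem:HL}
Let $d=\dim Y_a$. Then $\cH^{d-j}(Y_a,w)$ and $\cH^{d+j}(Y_a,w)$ have the same multiplicities $m_{\lambda,\alpha}$.
\end{lem}

\begin{proof}
Let $S$ be the coarse space of $Y_a$. It is quasi-projective with quotient singularities, so $\C_S[d]$ is its intersection complex. Since $dw$ is invariant under the stabilizers, the critical points of $w$ on $Y_a$ lie over critical points on $Y$. Hence $\phi_{w-\lambda}\C_S$ has compact support.

Embed $S$ as a dense open subset of a variety $\overline S$ on which $w$ extends to a projective morphism $\overline w:\overline S\to\A^1$. Let $P=\phi_{\overline w-\lambda}IC_{\overline S}[-1]$. The functor $\phi[-1]$ is exact for the perverse $t$-structure and commutes with proper direct images. So $\mathbb{H}^j(\overline w^{-1}(\lambda),P)$ is the space of vanishing cycles of ${}^pH^j(R\overline w_*IC_{\overline S})$ at $\lambda$. By the relative hard Lefschetz theorem \cite[6.2.10]{BBD}, the $j$-th power of a relatively ample class gives an isomorphism
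\[
\mathbb{H}^{-j}(\overline w^{-1}(\lambda),P)\longrightarrow\mathbb{H}^{j}(\overline w^{-1}(\lambda),P)
\]
which commutes with the monodromy.

The part of the support of $P$ lying in $S$ is compact, so it is open and closed in the support. It defines a direct summand of $P$, and cup product respects this splitting. The isomorphism therefore restricts to the vanishing cohomology of $S$, and (\ref{eq:sabbah}) gives the claim.
\end{proof}

\begin{prop}\label{pr:even}
For every Landau--Ginzburg model all the numbers $m_{\lambda,\alpha}(\cH^{\odd}(Y,w))$ are even.
\end{prop}

\begin{proof}
If $n-\dim Y_a$ is even, then $Y_a$ contributes the groups $\cH^{d+j}$ with $j$ odd. They are paired by Lemma \ref{lem:HL}.

The map $(p,\gamma)\mapsto(p,\gamma^{-1})$ is an involution of the inertia stack preserving $w$. It suffices to show that it preserves no component with $n-\dim Y_a$ odd. The eigenvalues of $\gamma$ on $T_pY$ are constant along $Y_a$. If $Y_a$ is preserved, the eigenvalues different from $\pm1$ occur in pairs $\zeta,\zeta^{-1}$. The canonical bundle is trivial, so $\det\gamma=1$ and $-1$ has even multiplicity. The number $n-\dim Y_a$ of eigenvalues different from $1$ is then even.
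\end{proof}

The property in Proposition \ref{pr:even} is unaffected by adding a constant to $w$, twisting by a power of $\hbar$, changing the sign of $\hbar$ or dualizing. So the choice of normalization plays no role below.

\section{Moduli space of cyclic modules.}\label{sect:X}

In this section we construct $X$, compute its odd cohomology and prove that it is Fano.

\subsection{Local model.}
Let $\Lambda=\C\langle x,y\rangle/(yx-\omega xy)$. It is free of rank $9$ over its centre $\C[u,v]$, where $u=x^3$ and $v=y^3$, and it is an Azumaya algebra where $uv\ne0$. Over this open set its left ideals of codimension three form a $\PP^2$-bundle. Let $\cP\to\A^2$ be the closure of that bundle in $\A^2\times\mathrm{Gr}(6,9)$.

The variety $\cP$ is irreducible of dimension four. Its points are pairs $(E,e)$ consisting of a three-dimensional $\Lambda$-module and a cyclic vector. We have $\tr x=\tr y=0$ on $E$, because this holds where $uv\neq0$. The torus $(\C^*)^2$ acts on $\cP$ by rescaling $x$ and $y$. Consider the following sections of $\det E$:
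\[
\delta_1=e\wedge xe\wedge x^2e,\qquad \delta_2=e\wedge ye\wedge y^2e,\qquad \delta_3=e\wedge xe\wedge ye .
\]

\begin{lem}\label{lem:smooth}
The sections $\delta_1,\delta_2,\delta_3$ have no common zero, and $\cP$ is smooth.
\end{lem}

\begin{proof}
Since $\cP\to\A^2$ is projective, every nonempty closed invariant subset contains a fixed point of the torus. A fixed point lies over the origin and is a monomial ideal. There are three such ideals of codimension three, and at each of them one of the $\delta_i$ is nonzero. This proves the first claim.

On the chart $\delta_i\ne0$ the three vectors forming $\delta_i$ are a basis of $E$. The chart is affine, and the matrix entries of $x$ and $y$ generate its ring of functions. We show that four functions suffice. A nonempty chart is then a closed four-dimensional subscheme of $\A^4$, hence equal to $\A^4$.

Where $\delta_1\neq0$, the matrix of $x$ is determined by $u$. The matrix of $y$ is determined by the three coordinates of $ye$, since $yx^ie=\omega^ix^iye$. The chart $\delta_2\ne0$ is symmetric.

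Where $\delta_3\neq0$ put $e'=xe$ and $e''=ye$. Let $(a_0,a_1,a_2)$, $(b_0,b_1,b_2)$ and $(c_0,c_1,c_2)$ be the coordinates of $xe'$, $xe''$ and $ye''$ in the basis $e,e',e''$. Note that $ye'=\omega xe''$. The vanishing of the traces gives $a_1=-b_2$ and $c_2=-\omega b_1$. The relation $yx=\omega xy$, applied to $e'$ and $e''$, then gives
\[
a_0=-a_2b_1-b_2^2,\qquad b_0=\omega a_2c_1-\omega^2b_1b_2,\qquad c_0=-\omega^2b_1^2-\omega b_2c_1 .
\]
So $a_2,b_1,b_2,c_1$ generate.
\end{proof}

The hypersurface $\cT=\{u=1\}\subset\cP$ is toric. On it $x^3=1$ and $\tr x=0$, so $E$ is the sum of the lines $L_i=\ker(x-\omega^{-i})$, $i\in\Z/3$. Write $e_i\in L_i$ for the components of $e$ and $y_i:L_{i-1}\to L_i$ for those of $y$. The vector $e$ is cyclic exactly when
\begin{equation}\label{eq:stable}
(e_i,y_i)\ne(0,0)\ \text{ for all } i,\qquad (e_0,e_1,e_2)\neq0 .
\end{equation}
The quotient of the open set (\ref{eq:stable}) of $\C^6$ by $(\C^*)^3$ is smooth and irreducible, so it is $\cT$. On it $v=y_0y_1y_2$.

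\subsection{The variety $X$ and its fibre $F$.}
The variety of the introduction is
\[
X=\bigl\{(s,t,p)\in(\C^6\setminus0)\times(\C^5\setminus0)\times\cP:\ u(p)=f(s),\ v(p)=g(t)\bigr\}/(\C^*)^2 .
\]
Here the first factor of the torus rescales $s$ and $x$, and the second rescales $t$ and $y$. The map $(f,g)$ is smooth on $(\C^6\setminus0)\times(\C^5\setminus0)$. Hence $X$ is smooth of dimension $11$, and the morphism $\pi:X\to\PP^5\times\PP^4$ is projective. The class $h=c_1(E)$ is $\pi$-ample. The $\delta_i$ descend to sections without common zeros, of classes
\begin{equation}\label{eq:delta}
[\delta_1]=h+3H_1,\qquad[\delta_2]=h+3H_2,\qquad[\delta_3]=h+H_1+H_2 .
\end{equation}

Let $F$ be the fibre of $X\to\PP^5$ over a point with $f(s)=1$. It is the sixfold
\begin{equation}\label{eq:F}
F=\{y_0y_1y_2=g(t)\}\subset\bigl((\C^5\setminus0)\times\cT\bigr)/\C^* .
\end{equation}
On $F$ we write $H$ for $H_2$. The coordinates $t_j$, $e_i$, $y_i$ have classes
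\[
H,\qquad \ell_i=c_1(L_i),\qquad D_i=\ell_i-\ell_{i-1}+H .
\]
We have $h=\sum\ell_i$ and $\sum D_i=3H$, and adjunction gives $c_1(F)=h+5H$.

Multiplication of $x$ by cube roots of unity defines an action of $\Z/3$ on $F$ over $\PP^4$. Let $\sigma$ be the generator which takes $\ell_i$ to $\ell_{i+1}$. The subscripts $+$ and $-$ will denote the eigenspaces of $\sigma$ with eigenvalues $\omega$ and $\omega^2$. Define $\xi\in H^2(F)_+$ and $\eta\in H^2(F)_-$ by the first of the equations
\begin{equation}\label{eq:fourier}
D_i=H+\omega^i\xi+\omega^{-i}\eta,\qquad
3\ell_i=h+(1-\omega)\omega^i\xi+(1-\omega^2)\omega^{-i}\eta .
\end{equation}
The second follows from $3\ell_i=h+D_i-D_{i+1}$.

Put $Z=\{f=1\}\subset\C^6$. The open set $X^\circ=\{f\ne0\}$ of $X$ is the free quotient
\begin{equation}\label{eq:cover}
X^\circ=(Z\times F)/\langle\sigma\rangle ,
\end{equation}
where $\sigma$ acts on $Z$ by a primitive cube root of unity. The Milnor fibre $Z$ is homotopic to a bouquet of $64$ five-spheres. Its Euler characteristic $-63$ is shared equally by the three characters, since the action is free. So $W_\pm=H^*(Z)_\pm$ is concentrated in degree $5$, and
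\begin{equation}\label{eq:21}
\dim W_+=\dim W_-=21 .
\end{equation}
Moreover $H^*_c(Z)_\pm\to H^*(Z)_\pm$ is an isomorphism. Indeed, $Z$ is the complement in a smooth projective cubic of a smooth divisor on which $\sigma$ acts trivially.

\subsection{Cohomology.}

\begin{lem}\label{lem:fibres}
Over the origin and over the points with $uv\ne0$, the cohomology of the fibre of $\cP\to\A^2$ has basis $1,h,h^2$. Over $(1,0)$ it has basis $1,h,h^2,\xi,\eta,h\xi,h\eta$.
\end{lem}

\begin{proof}
Where $uv\neq0$ the fibre is $\PP^2$. A general one-parameter subgroup with positive weights on $x,y$ contracts $\A^2$ to the origin, so the central fibre has the cohomology of $\cP$. This subgroup has at most three fixed points. By the Bia\l ynicki-Birula decomposition $\dim H^*(\cP)\le3$. The classes $1,h,h^2$ are nonzero, so they form a basis.

In the same way the fibre over $(1,0)$, which is a surface, has the cohomology of the toric variety $\cT$. This is $\C[\ell_0,\ell_1,\ell_2]/(\ell_iD_i,\ \ell_0\ell_1\ell_2)$, where now $H=0$. By (\ref{eq:fourier}) the three quadratic relations are equivalent to
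\[
\xi\eta=0,\qquad h\xi=(\omega^2-1)\eta^2,\qquad h\eta=(\omega-1)\xi^2 .
\]
The claim follows.
\end{proof}

Let $U=\{f=0\}\subset\PP^5$ be the cubic fourfold and $V=\{g=0\}\subset\PP^4$ the cubic threefold. Put $R=H^{\even}(F)$.

\begin{lem}\label{lem:R}
The ring $R$ is generated by $H^2(F)$, which has basis $\ell_0,\ell_1,\ell_2,H$. The classes $H^j\xi$, $H^jh\xi$ with $0\le j\le3$ form a basis of $R_+$, and the classes $H^j\eta$, $H^jh\eta$ form a basis of $R_-$. Also $H^4D_i=0$.
\end{lem}

\begin{proof}
Decompose the direct image of the constant sheaf under $F\to\PP^4$ according to the characters of $\sigma$. By Lemma \ref{lem:fibres}, the classes $1,h,h^2$ give a basis of the invariant part at every point. The part $+$ is supported on $V$, where $\xi,h\xi$ give a basis at every point, and similarly for the part $-$. The Leray--Hirsch argument now gives the stated bases, since $H^{\even}(V)$ has basis $1,H,H^2,H^3$. Finally, the divisor $y_i=0$ lies over the threefold $V$, so $H^4D_i=0$.
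\end{proof}

Pulling back to $Z\times F$ and projecting to the nontrivial characters of $H^*(Z)$ defines a map
\[
r:H^{\odd}(X)\longrightarrow (W_-\otimes R_+)\oplus(W_+\otimes R_-).
\]

\begin{prop}\label{pr:odd}
The map $r$ is an isomorphism, and $h,H_1,H_2$ is a basis of $H^2(X)$. In particular $H^{\odd}(X)$ lies in degrees $7$ to $15$, and it is generated by $H^7(X)$ and $H^9(X)$ under cup product with $H_2$.
\end{prop}

\begin{proof}
Since $H_c^*(Z)_\pm=W_\pm$, every element of the target comes from $H^*_c(X^\circ)$. So $r$ is surjective. The target has dimension $2\cdot21\cdot8=336$.

We bound $\dim H^{\odd}(X)$ using the Leray spectral sequence of $\pi$. By Lemma \ref{lem:fibres} the only higher direct images are $R^2\pi_*\C$ and $R^4\pi_*\C$. Let $\mathcal{K}_j$ be the quotient of $R^{2j}\pi_*\C$ by the constant subsheaf $\C h^j$, for $j=1,2$. It is the extension by zero of a local system of rank two on the disjoint union of $(\PP^5\setminus U)\times V$ and $U\times(\PP^4\setminus V)$. By (\ref{eq:cover}), on the first set this is the sum of the two nontrivial local systems of rank one defined by the cover $Z\to\PP^5\setminus U$. On the second set the same holds with the fourfold $Z'=\{g=1\}$, by the symmetry between $x$ and $y$. Thus the cohomology of $\mathcal{K}_j$ is
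\[
\bigl((W_+\oplus W_-)\otimes H^*(V)\bigr)\ \oplus\ \bigl(H^*(U)\otimes(H^4(Z')_+\oplus H^4(Z')_-)\bigr).
\]
The second summand is even, and the odd part of the first has dimension $42\cdot4$. The constant sheaves contribute only even classes. Hence $\dim H^{\odd}(X)\le 2\cdot42\cdot4=336$, and $r$ is bijective.

The sheaves $\mathcal{K}_j$ contribute nothing in total degree $2$, which gives the basis of $H^2(X)$. The last assertion follows from Lemma \ref{lem:R}.
\end{proof}

\subsection{Anticanonical degrees of curves.}

\begin{prop}\label{pr:fano}
The class $B=h+3H_1+3H_2$ is nef, and $c_1(X)=B+3H_1+2H_2$ is ample. If $\beta$ is the class of a connected curve with $H_1\cdot\beta>0$ and $H_2\cdot\beta>0$, then $c_1(X)\cdot\beta\ge6$.
\end{prop}

\begin{proof}
The class $c_1(X)$ restricts to $h+5H_2$ on $F$. By symmetry it restricts to $h+6H_1$ on a general fibre of $X\to\PP^4$. Hence $c_1(X)=h+6H_1+5H_2$. By (\ref{eq:delta}) the class $B$ is globally generated. It is also $\pi$-ample, so its sum with the pull-back of an ample class is ample.

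For $\beta$ as in the statement $c_1(X)\cdot\beta\ge5$. Suppose that equality holds. Then $B\cdot C=0$ for every irreducible component $C$ of the curve. Put $a=H_1\cdot C$ and $b=H_2\cdot C$. We have $a+b>0$ because $B$ is $\pi$-ample. The degrees of $\delta_1,\delta_2,\delta_3$ on $C$ are $-3b$, $-3a$ and $-2(a+b)$. If $a>0$, then $\delta_2$ and $\delta_3$ vanish on $C$, so $\delta_1$ has no zero on $C$. If $b>0$, then $\delta_1$ vanishes on $C$. Components of the two kinds are therefore disjoint. Both kinds occur, which contradicts connectedness.
\end{proof}

\section{Quantum cohomology of the fibre.}\label{sect:F}

In this section we study the quantum connection of the Fano manifold $F$ on $R_+\oplus R_-$. We write the points of $H^2(F)$ as $\tau=H\log Q+\sum\ell_i\log q_i$.

\subsection{Picard--Fuchs equations.}
Let $(\C^*)^4$ act on $\C^{11}$, with coordinates $t_j,e_i,y_i$, by the weights $H,\ell_i,D_i$. For the character $h+NH$ with $N\gg0$, the semistable set is given by (\ref{eq:stable}) and $(t,y_0y_1y_2)\neq0$. The quotient is a projective toric Deligne--Mumford stack, which maps to $\PP(1,1,1,1,1,3)$ by $(t,y_0y_1y_2)$. By (\ref{eq:F}), $F$ is the zero locus of a transverse section of the pull-back of $\mathcal{O}(3)$. This bundle is nef and comes from the coarse space, so it is convex. The variety $F$ misses the locus $t=0$, where all nontrivial stabilizers lie.

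Put $[a]_n=\prod_{k\le n}(a+k\hbar)\big/\prod_{k\le0}(a+k\hbar)$. The hypergeometric series attached to these data, restricted to $F$, is
\begin{equation}\label{eq:I}
I=e^{\tau/\hbar}\sum_{d\ge0}\ \sum_{d_0,d_1,d_2\in\Z}Q^dq_0^{d_0}q_1^{d_1}q_2^{d_2}\,
\frac{[3H]_{3d}}{[H]_d^5\,\prod_i[\ell_i]_{d_i}[D_i]_{n_i}},
\end{equation}
where $n_i=d+d_i-d_{i-1}$. We use the mirror theorem for zero loci of convex line bundles on toric stacks \cite[Theorem 25]{CCIT1}, see also \cite[Theorem 1.1]{W}. It says in particular that if $I=e^{\tau/\hbar}(1+O(\hbar^{-2}))$, then $I$ is the small $J$-function of $F$.

We also use two standard properties of $J$, see \cite[\S10.3]{CK}. For $a\in H^2(F)$ let $\widehat a=\hbar\,\partial_a$. First, $\widehat a\,\widehat b\,J=a\star b+O(\hbar^{-1})$. Second, a differential operator which annihilates $J$ gives a relation in quantum cohomology when $\widehat a$ is replaced by $a\star$ and $\hbar$ by $0$.

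\begin{prop}\label{pr:rel}
In the quantum cohomology of $F$ one has
\begin{equation}\label{eq:rel}
\begin{gathered}
\ell_i\star D_i=q_iD_{i+1},\qquad \ell_0\star\ell_1\star\ell_2=q_0q_1q_2,\\
H^{\star4}\star D_0\star D_1\star D_2=27Q\,H^{\star2}.
\end{gathered}
\end{equation}
If $q_0=q_1=q_2=q$, then
\begin{equation}\label{eq:c1xi}
\begin{aligned}
c_1(F)\star\xi&=c_1(F)\cup\xi+q(\omega-1)\xi,\\
c_1(F)\star\eta&=c_1(F)\cup\eta+q(\omega^2-1)\eta .
\end{aligned}
\end{equation}
\end{prop}

\begin{proof}
By (\ref{eq:stable}) the cup products $\ell_iD_i$ and $\ell_0\ell_1\ell_2$ vanish. So in a nonzero term of (\ref{eq:I}) some $d_j$ is nonnegative, and for each $i$ either $d_i\ge0$ or $n_i\ge0$. It follows that $d_{j+1}\ge-d$ and $d_{j+2}\geq-2d$. The coefficient of such a term is homogeneous of degree $-(5d+\sum d_i)\le-2d$, where $\hbar$ and divisor classes have degree one. Apart from the constant term, the only terms of degree greater than $-2$ are therefore
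\[
\frac{q_iD_{i+1}}{(\ell_i+\hbar)(D_i+\hbar)},\qquad i\in\Z/3 .
\]
Thus, for a scalar function $c$,
\[
I=e^{\tau/\hbar}\Bigl(1+\hbar^{-2}\bigl(c+\sum_iq_iD_{i+1}\bigr)+O(\hbar^{-3})\Bigr),
\]
and $I=J$. Differentiating twice, we find that $c_1(F)\star D_i$ equals $c_1(F)\cup D_i+q_iD_{i+1}-q_{i-1}D_i$ up to a multiple of $1$. When the $q_i$ are equal, the parts $+$ and $-$ of this identity are (\ref{eq:c1xi}).

Next we have
\begin{gather*}
\widehat\ell_i\widehat D_iI=q_i\widehat D_{i+1}I,\qquad \widehat\ell_0\widehat\ell_1\widehat\ell_2I=q_0q_1q_2I,\\
\widehat H^4\widehat D_0\widehat D_1\widehat D_2I=3Q(3\widehat H+\hbar)(3\widehat H+2\hbar)I .
\end{gather*}
The first two equations follow termwise from $[a]_n=(a+n\hbar)[a]_{n-1}$. So does the third for the terms with $d\ge1$, after cancelling the invertible factor $H+d\hbar$. For $d=0$ we have $\sum n_i=0$, so some $n_i\le0$. The corresponding term on the left is then divisible by $H^4D_i$, which is zero by Lemma \ref{lem:R}. The three equations give (\ref{eq:rel}).
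\end{proof}

From now on $q_0=q_1=q_2=q$. Then $\sigma$ is an automorphism of the Frobenius algebra $(R,\star)$, and it commutes with the connection (\ref{eq:qconn}).

\begin{lem}\label{lem:trace}
One has $\tr(\mu\,|\,R_+)=0$ and $\tr(\mu\circ c_1(F)\star\,|\,R_+)=2q(\omega^2-\omega)$.
\end{lem}

\begin{proof}
Let $N_+\subset R_+$ be the span of the $H^j\xi$, and $N_-\subset R_-$ the span of the $H^j\eta$. The eigenvalues of $\mu$ are $-2,-1,0,1$ on $N_+$ and $-1,0,1,2$ on $R_+/N_+$. This gives the first trace.

Only the degree-preserving component $K_0$ of $c_1(F)\star$ contributes to the second trace. It is self-adjoint, and it comes from curves of anticanonical degree one. Since $c_1(F)=(h+3H)+2H$ with $h+3H$ nef, these curves lie in fibres of $F\to\PP^4$. So $K_0$ commutes with cup product by $H$. By (\ref{eq:c1xi}) it acts on $N_+$ as $q(\omega-1)$ and on $N_-$ as $q(\omega^2-1)$.

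The Poincar\'e pairing between $R_+$ and $R_-$ is perfect, and $N_+$ is orthogonal to $N_-$ because $H^4\xi=0$. Hence $R_+/N_+$ is dual to $N_-$, and $K_0$ acts on it as $q(\omega^2-1)$. The trace is $-2q(\omega-1)+2q(\omega^2-1)$.
\end{proof}

\subsection{Fixed points of $\sigma$ on the spectrum.}
In this subsection all products are quantum products. Since $F$ is Fano, Lemma \ref{lem:R} and induction on the degree show that $h,H,\xi,\eta$ generate the algebra $(R,\star)$. Write $R=\bigoplus R_p$ for its decomposition into local algebras, $p\in\Spec R$, and let $1_p$ be the corresponding idempotents. At a fixed point of $\sigma$ one has $\xi=\eta=0$, so the point is determined by the values of $(h,H)$.

\begin{prop}\label{pr:fixed}
Let $p$ be a fixed point such that $\sigma$ acts nontrivially on $R_p$. Then $p$ is one of
\[
p_0=(3q,-3q),\qquad p_1=(3\omega q,0),\qquad p_2=(3\omega^2q,0).
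\]
The point $p_0$ can belong to $\Spec R$ only if $Q=-9q^5$. For $j=1,2$ one has $\dim R_{p_j}\in\{0,1,4\}$. The spaces $(R_{p_j})_\pm$ are one-dimensional if $\dim R_{p_j}=4$, and zero otherwise.
\end{prop}

\begin{proof}
By (\ref{eq:fourier}) the relations $\ell_iD_i=qD_{i+1}$ are equivalent to
\begin{align}
(h-3q)H+3\xi\eta&=0,\label{eq:a}\\
\bigl(h-3\omega q+(1-\omega)H\bigr)\xi+(1-\omega^2)\eta^2&=0,\label{eq:b}\\
\bigl(h-3\omega^2q+(1-\omega^2)H\bigr)\eta+(1-\omega)\xi^2&=0.\label{eq:c}
\end{align}
The relation $\ell_0\ell_1\ell_2=q^3$ gives $h^3-27q^3\in(\xi,\eta)$. So $h(p)$ is $3q$, $3\omega q$ or $3\omega^2q$.

Suppose that $h(p)=3q$ and $H(p)\neq-3q$. The coefficients of $\xi$ in (\ref{eq:b}) and of $\eta$ in (\ref{eq:c}) are then units of $R_p$. Hence $\xi\in(\eta^2)$ and $\eta\in(\xi^2)$, so $\xi=\eta=0$ in $R_p$ and $\sigma$ acts trivially. At $p_0$ the last relation in (\ref{eq:rel}) reads $(-3q)^5=27Q$, that is $Q=-9q^5$. If $h(p)\ne3q$, then $H(p)=0$ by (\ref{eq:a}), and $p$ is $p_1$ or $p_2$.

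Suppose that $p_1\in\Spec R$. In $R_{p_1}$, equation (\ref{eq:c}) shows that $\eta$ is a unit times $\xi^2$. Equation (\ref{eq:a}) then shows that $H$ is a unit times $\xi^3$. Also $h-3\omega q\in(\xi)$. So $R_{p_1}=\C[\xi]/(\xi^k)$ for some $k$. The last relation in (\ref{eq:rel}) is
\[
H^2\,(27Q-H^2D_0D_1D_2)=0 .
\]
It gives $H^2=0$ in $R_{p_1}$, so $k\le6$. The Frobenius trace is $\sigma$-invariant and is nonzero on the socle $\C\xi^{k-1}$. Therefore $k\equiv1\pmod3$, and $k$ is $1$ or $4$. If $k=4$, the parts $+$ and $-$ are spanned by $\xi$ and $\xi^2$. For $p_2$ exchange $\xi$ with $\eta$ and $\omega$ with $\omega^2$.
\end{proof}

\subsection{Exponents.}
Let $\cM=R[[\hbar]]$ with the connection (\ref{eq:qconn}). We need the following form of the classical splitting lemma. It allows $c_1(F)$ to take the same value at different points of the spectrum.

\begin{lem}\label{lem:split}
There is a decomposition $\cM=\bigoplus_{p}\cM_p$, preserved by $\hbar^2\nabla_{\partial/\partial\hbar}$, which reduces to $R=\bigoplus R_p$ modulo $\hbar$. Its summands are permuted by $\sigma$.
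\end{lem}

\begin{proof}
We work over the germ of $H^2(F)$ at $\tau$, to which the idempotents $1_p$ extend. The operators $\nabla_a=\partial_a+\hbar^{-1}a\star$, $a\in H^2(F)$, commute with each other and with $\nabla_{\partial/\partial\hbar}$. Choose $a$ taking distinct values at the points of $\Spec R$. The commutator with $a\star$ is then invertible on matrices with zero diagonal blocks. Solving order by order in $\hbar$, we find a gauge transformation $1+O(\hbar)$ which makes $\nabla_a$ block diagonal.

A $\nabla_a$-horizontal homomorphism between two different blocks is zero, since its lowest coefficient in $\hbar$ intertwines the operators $a\star$. By flatness this applies to the off-diagonal blocks of $\nabla_{\partial/\partial\hbar}$ and of all the $\nabla_b$. So the whole connection is block diagonal. The same remark shows that there is only one decomposition which lifts $\bigoplus R_p$ and is preserved by all the $\nabla_b$. Hence $\sigma$ permutes the summands. It remains to restrict to $\tau$.
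\end{proof}

Suppose that a connection on a free $\C[[\hbar]]$-module $\mathcal{N}$ is written in some basis as $\partial/\partial\hbar-\hbar^{-2}K+\hbar^{-1}K'+O(1)$. For an endomorphism $a$ of $\mathcal{N}/\hbar\mathcal{N}$ which commutes with $K$, put
\[
\rho(\mathcal{N},a)=\tr(aK').
\]
A change of basis of the form $1+O(\hbar)$ alters $K'$ by a commutator with $K$. So $\rho$ is independent of the basis, and it is additive on direct sums. If $\mathcal{N}$ has rank one, then $\mathcal{N}[\hbar^{-1}]\simeq\cE(K,\rho(\mathcal{N},1))$.

\begin{prop}\label{pr:exponent}
For all $q,Q\in\C^*$ the multiplicity of $\cE(3\omega q,1/3)$ in $(\cM_+\oplus\cM_-)[\hbar^{-1}]$ is odd.
\end{prop}

\begin{proof}
Consider first a free orbit of $\sigma$ on $\Spec R$, and let $p$ be one of its points. Projection to $\cM_p$ identifies both the part $+$ and the part $-$ of $\cM_p\oplus\sigma\cM_p\oplus\sigma^2\cM_p$ with $\cM_p$. So the orbit contributes an even number to every multiplicity. For a $\sigma$-invariant element $a\in R$, its contribution to $\rho(\cM_+,a\star)$ is
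\[
\rho(\cM_p,a\star)=\tr\bigl(\mu\circ(a\star1_p)\star\,|\,R\bigr)=0 ,
\]
because $\mu$ is skew-adjoint and quantum multiplication is self-adjoint.

For $j=1,2$ put
\[
\alpha_j=\rho\bigl((\cM_{p_j})_+,1\bigr)=\tr\bigl(\mu\circ 1_{p_j}\star\,|\,R_+\bigr),
\]
with $\alpha_j=0$ if $p_j\notin\Spec R$. Assume that $Q\ne-9q^5$. By Proposition \ref{pr:fixed} the only fixed points contributing to $\cM_+$ are $p_1$ and $p_2$, each with rank at most one. The values of $c_1(F)=h+5H$ at these points are $3\omega q$ and $3\omega^2q$. Taking $a=1$ and $a=c_1(F)$, we obtain from Lemma \ref{lem:trace}
\[
\alpha_1+\alpha_2=0,\qquad 3\omega q\,\alpha_1+3\omega^2q\,\alpha_2=2q(\omega^2-\omega).
\]
Hence $\alpha_1=-2/3$. In particular $(R_{p_1})_+\ne0$, so $\dim R_{p_1}=4$.

These conclusions also hold for $Q=-9q^5$. Fix $q$ and let $Q$ tend to this value. The coordinates of $p_1$ do not depend on $Q$, so in the limit $\dim R_{p_1}\ge4$. Equality holds by Proposition \ref{pr:fixed}. Thus no other point of the spectrum tends to $p_1$. The idempotent $1_{p_1}$ is then continuous in $Q$, and so is $\alpha_1$.

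Since $R_-$ is dual to $R_+$ and $\mu$ is skew-adjoint, $\rho((\cM_{p_1})_-,1)=2/3$. Therefore
\[
(\cM_{p_1})_+[\hbar^{-1}]\simeq\cE(3\omega q,1/3),\qquad (\cM_{p_1})_-[\hbar^{-1}]\simeq\cE(3\omega q,2/3),
\]
and $p_1$ contributes exactly $1$ to the multiplicity in question. At $p_0$ and $p_2$ the class $c_1(F)$ takes the values $-12q$ and $3\omega^2q$. Both differ from $3\omega q$, so these points contribute nothing.
\end{proof}

\section{Rational Gromov--Witten invariants of $X$ and oscillating integrals.}

In this section we show that the odd quantum connection of $X$ is determined by that of $F$, and then compare it with Proposition \ref{pr:even}. Fix $\tau=h\log q+\tau_1H_1+\tau_2H_2$. Its restriction to $F$ has $q_0=q_1=q_2=q$ and $Q=e^{\tau_2}$.

For a nonzero curve class $\beta$ consider the operator
\[
T_\beta(\gamma)=\mathrm{ev}_{2*}\bigl(\mathrm{ev}_1^*\gamma\cap[\overline{M}_{0,2}(X,\beta)]^{\mathrm{vir}}\bigr)
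\]
on $H^*(X)$. It lowers the degree by $2c_1(X)\cdot\beta-2$. By the divisor axiom
\begin{equation}\label{eq:divisor}
c_1(X)\star\gamma=c_1(X)\cup\gamma+\sum_{\beta\neq0}(c_1(X)\cdot\beta)\,e^{\tau\cdot\beta}\,T_\beta(\gamma).
\end{equation}

\begin{lem}\label{lem:vanish}
If $H_1\cdot\beta>0$, then $T_\beta$ vanishes on $H^{\odd}(X)$.
\end{lem}

\begin{proof}
We may assume that $\beta$ is the class of a connected curve, and we use Propositions \ref{pr:odd} and \ref{pr:fano}. If $H_2\cdot\beta>0$, then $T_\beta$ lowers the degree by at least $10$. It vanishes on $H^{\odd}(X)$, which lies in degrees $7$ to $15$.

If $H_2\cdot\beta=0$, the stable maps lie in fibres of $X\to\PP^4$. Then $\mathrm{ev}_1^*H_2=\mathrm{ev}_2^*H_2$, and $T_\beta$ commutes with cup product by $H_2$. Since $c_1(X)\cdot\beta\ge3$, it lowers the degree by at least $4$. So it kills $H^7(X)$ and $H^9(X)$, which generate $H^{\odd}(X)$.
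\end{proof}

\begin{prop}\label{pr:reduction}
The map $r$ induces an isomorphism of connections
\[
\cQ^{\odd}(X,\tau)\simeq\bigl((W_-\otimes\cM_+)\oplus(W_+\otimes\cM_-)\bigr)[\hbar^{-1}].
\]
\end{prop}

\begin{proof}
Let $j:Z\times F\to X$ be the \'etale map given by (\ref{eq:cover}). Since $H^1(Z)=H^2(Z)=0$, we have $j^*c_1(X)=1\otimes c_1(F)$. The spaces $W_\pm$ lie in degree $5=\dim X-\dim F$, so $r$ takes $\mu$ to $1\otimes\mu$.

By Lemma \ref{lem:vanish} it remains to consider the terms of (\ref{eq:divisor}) with $H_1\cdot\beta=0$. The corresponding stable maps lie in fibres of $X\to\PP^5$. After the \'etale base change $Z\to\PP^5$ their moduli stack becomes
\[
Z\times\coprod_{\beta'\mapsto\beta}\overline{M}_{0,2}(F,\beta').
\]
In genus zero the factor $Z$ contributes no obstructions, so the virtual class is the product of $[Z]$ with the virtual classes for $F$. Proper push-forward in Borel--Moore homology commutes with \'etale pull-back. Hence
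\[
j^*\circ T_\beta=\Bigl(1\otimes\sum_{\beta'\mapsto\beta}T^F_{\beta'}\Bigr)\circ j^* ,
\]
where $T^F_{\beta'}$ is the analogous operator for $F$. We have $c_1(X)\cdot\beta=c_1(F)\cdot\beta'$ and $\tau\cdot\beta=\tau|_F\cdot\beta'$. So $r$ takes $c_1(X)\star$ to $1\otimes c_1(F)\star$.
\end{proof}

\begin{thm}\label{th:main}
The variety $X$ is a Fano manifold of dimension $11$ and Picard number $3$. For every $\tau=h\log q+\tau_1H_1+\tau_2H_2$ in $H^2(X,\C)$, the connection $\cE(3\omega q,1/3)$ has odd multiplicity in $\cQ^{\odd}(X,\tau)$. Consequently there is no Landau--Ginzburg model $(Y,w)$, variety or orbifold, of any dimension, such that
\[
\cQ^{\odd}(X,\tau)\simeq\cH^{\odd}(Y,w)
\]
as connections over $\C((\hbar))$.
\end{thm}

\begin{proof}
The first assertion is contained in Propositions \ref{pr:odd} and \ref{pr:fano}. By Proposition \ref{pr:reduction} and (\ref{eq:21}), the multiplicity is $21$ times the one in Proposition \ref{pr:exponent}, so it is odd. The last assertion follows from Proposition \ref{pr:even}.
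\end{proof}

\begin{cor}
In every dimension at least $11$ there is a Fano manifold whose odd quantum connection is not that of a Landau--Ginzburg model, for any class $\tau\in H^2$.
\end{cor}

\begin{proof}
Take $X\times\PP^k$. By the K\"unneth formula its odd quantum connection is the tensor product of that of $X$ with the quantum connection of $\PP^k$. The latter is formally a sum of connections $\cE(\lambda_i,0)$ with $k+1$ distinct values $\lambda_i$. Consider the element $\sum_\lambda m_{\lambda,1/3}\,[\lambda]$ of the group ring $\mathbb{F}_2[\C]$. It is nonzero for $X$, and passing to $X\times\PP^k$ multiplies it by $\sum_i[\lambda_i]$. This group ring is a domain, so some multiplicity remains odd.
\end{proof}

\begin{cor}\label{cor:HT}
Consider a smooth projective family over a punctured disc whose fibres are deformation equivalent to $X$. Then the limit mixed Hodge structure on $H^7$ has $\mathrm{Gr}^W_7\neq0$. In particular it is not of Hodge--Tate type.
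\end{cor}

\begin{proof}
By Proposition \ref{pr:reduction} and (\ref{eq:c1xi}), the degree-preserving component of $c_1(X)\star$ at $\tau=0$ acts on $H^7(X)$ with eigenvalues $\omega-1$ and $\omega^2-1$. Each eigenspace has dimension $21$. Gromov--Witten invariants are deformation invariant, so the monodromy preserves these eigenspaces. The logarithm of its unipotent part therefore has a Jordan block of odd size. Such a block contributes to $\mathrm{Gr}^W_7$.
\end{proof}

\begin{rem}
The obstruction is not visible in the Hodge numbers. By Proposition \ref{pr:odd}, those of $H^{\odd}(X)$ are the Hodge numbers of a sum of Tate twists of the middle cohomology of a cubic fivefold. The obstruction does use odd cohomology in an essential way. Theorem \ref{th:main} therefore does not decide whether the quantum period of $X$ is the period of a Laurent polynomial, in the sense of \cite{CCGGK}. It shows that no Calabi--Yau compactification of such a polynomial, smooth or orbifold, can give the whole quantum connection.
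\end{rem}

\begin{rem}
It remains open which enlargement of the class of pairs $(Y,w)$ supplies a mirror for every Fano manifold. The proof of Proposition \ref{pr:even} suggests one candidate. If an orbifold is twisted by a Brauer class, the sectors of $\gamma$ and $\gamma^{-1}$ carry mutually inverse local systems, and their exponents need no longer agree. Our argument does not exclude such noncommutative models. We expect that $X$ has a mirror of this kind, with a Brauer class of order three, but we have not constructed one.
\end{rem}

\end{document}
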